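\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbf P}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\WW}{\mathbf W}
\newcommand{\MM}{\mathcal M}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\BB}{\mathcal B}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\laweq}{\overset{\rm law}=}

\begin{document}

\title[Classification of Gibbs--Markov families]{Classification of Gibbs--Markov measures and extremal processes of the two-dimensional Gaussian Free Field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the stochastically absolutely continuous families of random measures, indexed by planar domains, that restrict to subdomains by the Gibbs--Markov rule of the Gaussian Free Field. No moment, tail or symmetry assumption is made. Every such family is a superposition of subcritical, critical and atomic multiplicative chaos. In particular, the tail condition can be removed from Biskup and Louidor's characterization of the critical Liouville measure, as they conjectured. Their dilation condition can be removed too if the measures have no atoms. We also show that every shift-invariant Gibbs--Markov point process is a decorated Cox process directed by chaos measures. Both results follow from a representation theorem for measures that depend locally and monotonically on the field.
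\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Gaussian Free Field (GFF) in a bounded open set $D\subset\C$ is the centered Gaussian distribution $h^D$ whose covariance is the Dirichlet Green function, normalized here as $-\log|x-y|+O(1)$. For open $V\subseteq D$ it splits as $h^D=h^V+\Phi^{D,V}$, where the summands are independent and $\Phi^{D,V}$ is harmonic in $V$. This is the \emph{Gibbs--Markov property}. We ask how much it alone says about the extremes of the field.

Biskup and Louidor \cite{BL16,BL} proved that the positions and centered heights of the extreme local maxima of the discrete GFF converge to a Cox process,
\begin{equation}\label{cox}
\mathrm{PPP}\bigl(Z^D(dx)\otimes e^{-2u}du\bigr).
\end{equation}
(Our normalization turns their constant $\alpha$ into $2$.) They showed that $Z^D\laweq e^{2\Phi^{D,V}}Z^V$ when $D\setminus V$ is Lebesgue null, that $Z^D$ is conformally covariant, and that it is a multiple of the critical Liouville Quantum Gravity measure. The identification rests on a uniqueness theorem \cite[Theorem~2.8]{BL}. Its hypotheses are the Gibbs--Markov rule, stochastic absolute continuity, covariance under shifts and dilations, and the exact asymptotic
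\begin{equation}\label{tail}
E\bigl(M^D(A)e^{-\lambda M^D(D)}\bigr)\sim c\log(1/\lambda)\int_A\operatorname{rad}_D(x)^2\,dx,\qquad\lambda\downarrow0,
\end{equation}
where $\operatorname{rad}_D$ is the conformal radius. This last hypothesis is the hard one to verify, and \cite[Conjecture~2.11]{BL} predicts that it follows from the others.

Later work described the clusters around the local maxima \cite{BL18}, proved joint convergence with the field \cite{BGL}, and sharpened \eqref{tail} to a Cauchy tail \cite{Wong}. The uniqueness theorems known to us, however, still assume either a moment \cite{ARV,RSV,Shamov,BL19} or a tail asymptotic such as \eqref{tail}. This leaves two questions.
\begin{enumerate}
\item Which random measures obey the Gibbs--Markov rule, if nothing is assumed about their tails or symmetries?
\item Is the Poisson structure in \eqref{cox} itself a consequence of that rule?
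\end{enumerate}
We answer both. The conjecture is a special case of the first answer.

The proof has three parts. A bounded martingale first turns a Gibbs--Markov family into a measure that is a local, increasing function of the GFF. We then show that any such measure has a first moment once it is restricted to points whose circle averages stay below a barrier. This is the main step, and it takes the place of \eqref{tail}. Finally, the first moment lets us view the field from a typical point of the measure, where its law can be computed.

\section{Main results}

\subsection{Gibbs--Markov families}
As in \cite{BL}, let $\mathfrak D$ consist of the non-empty bounded open sets $D\subset\C$ such that $D$ and $\partial D$ have finitely many components, none of them a single point. Fix $\gamma>0$. A \emph{$\gamma$-family} assigns to each $D\in\mathfrak D$ the law of a random Radon measure $M^D$ on $D$, subject to two conditions.
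\begin{itemize}
\item[(AC)] If $A\subseteq D$ is Borel and $\Leb(A)=0$, then $M^D(A)=0$ a.s.
\item[(GM)] If $D,V\in\mathfrak D$ are disjoint, then $M^{D\cup V}$ has the law of the sum of independent copies of $M^D$ and $M^V$. If instead $V\subseteq D$ and $\Leb(D\setminus V)=0$, then
\begin{equation}\label{GM}
M^D(dx)\laweq e^{\gamma\Phi^{D,V}(x)}M^V(dx),
\end{equation}
where $\Phi^{D,V}$ and $M^V$ are independent and the right side is extended by zero.
\end{itemize}
The family is \emph{shift invariant} if $M^{z+D}(z+dx)\laweq M^D(dx)$ for all $z\in\C$ and $D\in\mathfrak D$.

Let $h_t(x)$ be the average of a GFF $h$ over the circle of radius $e^{-t}$ about $x$. The subcritical and critical chaos measures are the limits in probability, as $t\to\infty$,
\[
\mu_\beta(dx):=\lim\frac{e^{\beta h_t(x)-\beta^2t/2}}{2-\beta}\,dx\quad(0\le\beta<2),\qquad
\mu_2(dx):=\lim\sqrt t\,e^{2h_t(x)-2t}\,dx .
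\]
We need mixtures of these in which the parameter may depend on position. A \emph{kernel} is a measurable family $\sigma=(\sigma_x)_{x\in\C}$ of finite measures on $[0,2]$, defined up to a null set of $x$. Its chaos $\MM_\sigma(dx,d\beta)$ is
\begin{equation}\label{chaos}
\lim_{t\to\infty}\frac{e^{\beta h_t(x)-\beta^2t/2}}{2-\beta}\,\sigma_x(d\beta)\,dx\ \text{ on }\{\beta<2\},\qquad
\sigma_x(\{2\})\,\mu_2(dx)\ \text{ on }\{\beta=2\};
\end{equation}
see Section~\ref{s:chaos}. We write $\Mbar_\sigma$ for the marginal in $x$, and add a superscript $D$ when $h=h^D$. If $\sigma_x=\sigma$ for all $x$, then $\Mbar_\sigma=\int\mu_\beta\,\sigma(d\beta)$.

A kernel is \emph{admissible} if $\Mbar^D_\sigma$ is a.s.\ a Radon measure on $D$ for every $D\in\mathfrak D$. By Theorem~\ref{t:local} below, this holds whenever $x\mapsto\sigma_x([0,2])$ is locally integrable.

\subsection{Classification of random measures}

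\begin{theorem}[Classification]\label{t:main}
Let $\gamma>0$. The formula
\begin{equation}\label{laplace}
E\exp\Bigl\{-\int f\,dM^D\Bigr\}=E\exp\Bigl\{-\int f(x)^{\beta/\gamma}\,\MM^D_\sigma(dx,d\beta)\Bigr\},
\end{equation}
for all $D\in\mathfrak D$ and Borel $f\ge0$, defines a bijection between $\gamma$-families and admissible kernels carried by $(0,\gamma\wedge2]$. The family is shift invariant if and only if $\sigma_x$ does not depend on $x$. Under shift invariance, {\rm(AC)} follows from {\rm(GM)}.
\end{theorem}

The part of $\sigma$ at $\beta=\gamma$ gives ordinary chaos. The part with $\beta<\gamma$ gives purely atomic measures of the type constructed in \cite{BJRV,DRSV1}. Excluding atoms therefore yields a characterization that needs no symmetry at all.

\begin{corollary}[Non-atomic families]\label{c:diffuse}
Suppose that the measures of a $\gamma$-family a.s.\ have no atoms. If $\gamma\le2$, then $M^D(dx)\laweq c(x)\mu^D_\gamma(dx)$ for a deterministic function $c\ge0$ that does not depend on $D$. It is constant if the family is shift invariant. If $\gamma>2$, then $M^D=0$.
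\end{corollary}

Alternatively, one may allow atoms and assume covariance under a single dilation.

\begin{corollary}[One dilation suffices]\label{c:conj}
Let $\{M^D\}$ be shift invariant, not identically zero, and obey {\rm(GM)}. Suppose that, for one $\lambda\in(0,\infty)\setminus\{1\}$ and some $\kappa\in\R$, we have $M^{\lambda D}(\lambda\,dx)\laweq\lambda^\kappa M^D(dx)$ for all $D$. Then $\sigma=c\delta_\beta$, where $c>0$ and $\beta\in(0,\gamma\wedge2]$ solves
\begin{equation}\label{kappa}
\frac2\beta+\frac\beta2=\frac\kappa\gamma .
\end{equation}
Moreover, $M^{f(D)}\circ f\laweq|f'|^\kappa M^D$ for every conformal bijection $f$ between sets in $\mathfrak D$. If $\gamma=2$ and $\kappa=4$, then $M^D\laweq c\mu_2^D$.
\end{corollary}

The last sentence applies to $\{Z^D\}$ itself. Hence every family obeying conditions (0--3) of \cite[Theorem~2.8]{BL} is a constant multiple of $\{Z^D\}$, and so obeys \eqref{tail} unless it is zero. This proves \cite[Conjecture~2.11]{BL}, with the unavoidable exception of the zero family.

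\subsection{Extremal processes}
Now consider random measures $\eta^D$ on $D\times\R$ that are a.s.\ finite on $K\times[t,\infty)$ for all compact $K\subset D$ and $t\in\R$. Let $\tau_\varphi$ be the push-forward by $(x,u)\mapsto(x,u+\varphi(x))$. For such measures, (GM) is understood with \eqref{GM} replaced by
\begin{equation}\label{GM2}
\eta^D\laweq\tau_{\Phi^{D,V}}\eta^V .
\end{equation}
Shifts act on the first coordinate. Let $\mathcal N$ be the space of locally finite point measures on $(-\infty,0]$ with a point at $0$.

\begin{theorem}[Cox structure]\label{t:points}
Let $\{\eta^D\}$ be a shift-invariant family of point processes obeying {\rm(GM)}. There is a unique finite measure $\sigma$ on $(0,2]\times\mathcal N$ such that, for every $D$,
\[
\eta^D\laweq\sum_i\sum_{v\in\zeta_i}\delta_{(x_i,\,u_i+v)},
\]
where, given $h^D$, the points $(x_i,u_i,\zeta_i)$ form a Poisson process with intensity
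\begin{equation}\label{intensity}
\int_{\beta\in(0,2]}\mu_\beta^D(dx)\,\beta e^{-\beta u}du\;\sigma(d\beta,d\zeta).
\end{equation}
Every finite $\sigma$ occurs. The measure $\sigma$ is carried by $\{\beta=2\}$ if either of the following holds:
\begin{enumerate}
\item for one $\lambda\ne1$ and all $D$, the map $(x,u)\mapsto(\lambda x,u+2\log\lambda)$ sends $\eta^D$ to $\eta^{\lambda D}$ in law;
\item for some $D$ and some closed disc $K\subset D$, we have $P(\eta^D(K\times[t,\infty))>0)\le e^{-(2-o(1))t}$ as $t\to\infty$.
\end{enumerate}
\end{theorem}

In both cases $\eta^D$ is the process \eqref{cox}, with $Z^D=c\mu_2^D$ and independent, identically distributed decorations. Thus the Poisson structure, the conformal covariance and the Liouville intensity found in \cite[Theorems~2.1, 2.5 and~2.9]{BL} hold for every process with these soft properties, whether or not it comes from the discrete GFF.

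\subsection{Local measures}
Let $h^\circ$ be the whole-plane GFF with $h^\circ_0(0)=0$. Let $\PP$ be the $\sigma$-finite law of $h=h^\circ+c$, where the constant $c$ is distributed according to Lebesgue measure.

A \emph{local measure} is a measurable map $h\mapsto\Lambda(h)$, with values in the Radon measures on $\C$, that has two properties. For each open $V$, the restriction $\Lambda|_V$ agrees $\PP$-a.e.\ with a function of $h|_V$. For each Lebesgue-null $A$, we have $\Lambda(A)=0$ a.e. We call $\Lambda$ \emph{monotone} if $\Lambda(h+\varphi)\ge\Lambda(h)$ a.e.\ for each compactly supported Lipschitz function $\varphi\ge0$.

\begin{theorem}[Representation of local measures]\label{t:local}
The map $\sigma\mapsto\Mbar_\sigma$ is a bijection from admissible kernels onto monotone local measures. Every kernel whose total mass is locally integrable is admissible.
\end{theorem}

\subsection{Remarks}
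\ \smallskip

\noindent(1) \emph{Earlier uniqueness results.} Shamov \cite{Shamov} characterizes subcritical chaos by its exact response to Cameron--Martin shifts, assuming a $\sigma$-finite expectation. Theorem~\ref{t:local} assumes neither, but it needs locality and is specific to the GFF. The subcritical characterization in \cite{BL19} prescribes the first moment, and the results of \cite{ARV,RSV} on the $\star$-equation need a moment of order above one. In \cite[Remark~6.9]{BL} the dilation condition is dropped at the price of a uniform version of \eqref{tail}.

\smallskip\noindent(2) \emph{Branching analogues.} On trees, Corollary~\ref{c:conj} corresponds to the description of the fixed points of the smoothing transform \cite{DL,BK,ABM}. This connection was pointed out in \cite{BL}. The closest analogue of Theorem~\ref{t:points}(1) is due to Maillard and Mallein \cite{MM}; see \cite{CGS,CCSZ} for related results on branching Brownian motion. Without dilations, the problem resembles the classification of entire solutions of the Fisher--KPP equation, recently obtained by Guo, Wang and Zhou \cite{GWZ}. We do not use these results, since \eqref{GM} is not a closed equation for a real random variable.

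\smallskip\noindent(3) \emph{Borrowed tools.} The martingale of Section~\ref{s:red} adapts the multiplicative martingales of \cite{BK,ABM}. Rooted measures go back to Peyri\`ere and are used to prove uniqueness in \cite{Shamov}. Barriers and Bessel processes are standard in the construction of critical chaos \cite{DRSV1,DRSV2,Powell}. Section~\ref{s:id} is a variant of the classical computation of the space-time Martin boundary of killed Brownian motion. The main new ingredient is Proposition~\ref{p:tame}.

\smallskip\noindent(4) \emph{Scope.} For $\gamma=2$, shift invariance alone does not single out $\mu_2$, because every finite measure on $(0,2]$ gives a solution. Theorem~\ref{t:points} describes the possible limits of lattice models but does not prove that a given model converges. We do not treat non-monotone local measures, nor the uniqueness conjecture for the $\star$-equation in \cite[Section~4.1]{DRSV1}.

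\subsection{Outline}
Section~\ref{s:pre} collects facts about the field. Section~\ref{s:red} deduces all the other results from Theorem~\ref{t:local}. Section~\ref{s:mom} proves the first-moment bound, and Section~\ref{s:id} completes the proof of Theorem~\ref{t:local}.

\section{Preliminary considerations}\label{s:pre}

\subsection{The whole-plane field}
We recall some standard facts; see \cite{BP}. The measure $\PP$ lives on $H^{-1/2}_{\rm loc}(\C)$. It is invariant under similarities of the plane and under the addition of constants. For a $\sigma$-finite measure, ``independent'' means that the joint law is a product.

For bounded open $V$ we write $h=h^V+\Phi_V$, where $h^V$ is a Dirichlet GFF in $V$, and $\Phi_V$ is independent of $h^V$ and harmonic in $V$. We use the same notation for $h^D$. If $\overline V\subset D$ and $\varphi$ is harmonic in $D$, the Cameron--Martin theorem shows that
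\begin{equation}\label{equiv}
\text{the laws of }h|_V\text{ and }(h^D+\varphi)|_V\text{ have the same null sets.}
\end{equation}
Local measures can therefore be evaluated on $h^D+\varphi$.

The \emph{modes} of $h$ about $x$ are the coefficients in the expansion
\[
h(x+e^{-t+i\theta})=X_t+\sum_{j\ge1}\bigl(\xi_j(t)\cos j\theta+\xi'_j(t)\sin j\theta\bigr).
\]
We call $X_t=h_t(x)$ the \emph{radial part} and the sum the \emph{lateral part}. For fixed $x$ the modes are independent. The process $X$ is a two-sided Brownian motion whose value at any fixed time is Lebesgue distributed and independent of the increments. The other modes are stationary Ornstein--Uhlenbeck processes with covariance $e^{-j|t-s|}/j$.

By Kolmogorov's criterion we may take every mode to be jointly continuous in $(x,t)$. The point $x$ and the modes about it determine $h$, because no non-zero element of $H^{-1/2}_{\rm loc}$ is supported at a point.

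We will often use the following consequence of the Borell--Tsirelson and Anderson inequalities.
\begin{itemize}
\item[(G)] Let $(m_i)$ be a separable family of signed measures of total mass zero such that $Y:=\sup_i|(h^\circ,m_i)|$ is a.s.\ finite. Then $P(Y>r)\le Ce^{-cr^2}$. The same constants work after translating or dilating the family, and after replacing the field by an independent centered Gaussian summand of it.
\end{itemize}
Set $R_T(x):=\sum_{j\ge1}e^{-j}(|\xi_j(T)|+|\xi_j'(T)|)$. Versions of the next lemma are well known; see \cite{DRSV2,HRV,Powell}.

\begin{lemma}\label{l:unif}
There is a universal constant $A\ge1$ such that, for every compact $K$, the following hold $\PP$-a.e.
\begin{enumerate}
\item[(a)] $\sup_{x\in K}|h_t(x)|-2t\to-\infty$ as $t\to\infty$.
\item[(b)] For all large integers $T$, all $x\in K$ and all $z$ with $|z-x|\le e^{-T}$, we have $R_T(x)\le A\sqrt T$ and $|h_T(x)-h_T(z)|\le A\sqrt T$.
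\end{enumerate}
\end{lemma}

\begin{proof}
Chaining shows that $E\sup_{|x|\le1}(|\xi_j(0)|+|\xi'_j(0)|)$ grows at most polynomially in $j$. So (G) applies to the supremum of either quantity in (b) over a disc of radius $e^{-T}$. A union bound over $O(e^{2T})$ discs and the Borel--Cantelli lemma give (b).

For (a) it suffices, by symmetry, to bound $\hat h_t:=h_t-h_0$ from above. For $n\ge2$ and $z\in e^{-n}\Z^2$, put $V_t:=\hat h_t(z)-2t$ and
\[
Y:=\sup\bigl\{|\hat h_t(x)-\hat h_n(z)|\colon|x-z|\le e^{-n},\ t\in[n,n+1]\bigr\}.
\]
Let $\tilde P$ be the law tilted by $e^{2\hat h_n(z)-2n}$, so that $dP=e^{-2n-2V_n}d\tilde P$. Up to a constant, the tilt adds $2\min\{n,\log_+(1/|\cdot-z|)\}$ to the field. Under $\tilde P$, therefore, $V$ is a standard Brownian motion on $[0,n]$ and $Y$ has Gaussian tails uniformly in $n$.

It follows that $P(V_n+Y\ge\log n)\le Ce^{-2n}n^{-2}$. By the Borel--Cantelli lemma, for all large $n$ we have $\hat h_t\le2t+\log n$ for all $t\in[0,n]$, throughout a neighborhood of $K$.

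Next, the reflection principle gives, for $j\ge0$,
\[
\tilde P\Bigl(\max_{[0,n]}V\le\log n,\ V_n\ge-j-1\Bigr)\le C(j+\log n)^3n^{-3/2}.
\]
Fix $L>0$. We split according to the value of $V_n$ and apply H\"older's inequality:
\[
P\Bigl(V_n+Y\ge-L,\ \max_{[0,n]}V\le\log n\Bigr)
\le Ce^{-2n}\sum_{j\ge0}e^{2j}\Bigl(\frac{(j+\log n)^3}{n^{3/2}}\Bigr)^{3/4}\tilde P(Y\ge j-L)^{1/4}.
\]
This is at most $C_Le^{-2n}(\log n)^3n^{-9/8}$, which is summable over $n$ and the $O(e^{2n})$ relevant points $z$. Since $L$ is arbitrary, (a) follows.
\end{proof}

\subsection{Chaos measures}\label{s:chaos}
The limit defining $\mu_2$ exists, is non-zero and has no atoms \cite{DRSV1,DRSV2,HRV,JS}; see \cite[Section~2.4]{Powell} for the statement with circle averages. Translation covariance and Fubini's theorem show that it a.s.\ does not charge a given null set.

The first limit in \eqref{chaos} is taken on sets where $|x|$ and $\sigma_x([0,2])$ are bounded and $\beta\le2-\delta$. These pieces are then glued together. On such a set, the covariance of $\beta h^\circ_t(x)$ is at most that of $(2-\delta)h^\circ_t(x)$ plus a constant. Kahane's convexity inequality and the standard moment bounds \cite{Kahane,BP} thus give $p>1$ and $\epsilon>0$ such that the mass of a square $S$ has $p$-th moment at most $C\Leb(S)^{1+\epsilon}$, uniformly in $t$.

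Shamov's approximation theorem \cite[Theorem~3]{Shamov} states that uniformly integrable chaos approximations converge in $L^1$ if the covariances converge in measure and the smoothing operators converge strongly on the Cameron--Martin space. It applies here, so the limit exists. Summing the moment bound over small squares shows that $\Mbar_\sigma$ has no atoms.

By construction, $\MM_\sigma$ depends locally on $h$ and does not charge a given null set of $x$. For the continuous shifts $\varphi$ used below it satisfies
\begin{equation}\label{weyl}
\MM_\sigma(h+\varphi)(dx,d\beta)=e^{\beta\varphi(x)}\MM_\sigma(h)(dx,d\beta).
\end{equation}

For $\beta<2$, let $\WW_\beta$ be the following $\sigma$-finite law of the modes. The value $X_0$ has law $e^{\beta s}ds$. From there $X$ is a Brownian motion, with drift $\beta$ for positive times and no drift for negative times. The lateral modes are independent of $X$ and stationary as before. Weighting $\PP$ by $e^{\beta X_T-\beta^2T/2}$ produces this law on $(-\infty,T]$. In the limit we obtain the usual Girsanov formula for chaos: on $\{\beta<2\}$,
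\begin{equation}\label{girsanov}
\MM_\sigma(dx,d\beta)\,\PP(dh)=(2-\beta)^{-1}\sigma_x(d\beta)\,dx\;\WW_\beta,
\end{equation}
where $h$ is described by its modes about $x$.

\subsection{The field seen from a random point}
The \emph{rooted measure} of a random measure $\nu$ is $\nu(h)(dx)\PP(dh)$. Under it, modes are always taken about the root $x$. Locality implies that the Markov property survives away from the root.

\begin{lemma}\label{l:markov}
Let $B$ be an open disc, let $\nu$ be a finite random measure on $B$ that is a function of $h|_B$, and let $e^{-T}>\operatorname{diam}B$. Under the rooted measure of $\nu$, for $t<T$,
\begin{equation}\label{outside}
h(x+e^{-t+i\theta})=h'(x+e^{-t+i\theta})+X_T+\sum_{j\ge1}e^{-j(T-t)}\bigl(\xi_j(T)\cos j\theta+\xi_j'(T)\sin j\theta\bigr),
\end{equation}
where, given $x$ and the modes on $[T,\infty)$, the field $h'$ is a Dirichlet GFF in the exterior of $B(x,e^{-T})$. In particular, $(X_{T-s}-X_T)_{s\ge0}$ is conditionally a standard Brownian motion, independent of the lateral part of $h'$.
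\end{lemma}

\begin{proof}
Formula \eqref{outside} defines $h'$ as a linear function of $h$. For a fixed point $x$ under $\PP$, the assertion is the Markov property of the modes. Apply it at the center of $B$ to write $h=h^{(1)}+h^{(2)}$. Here $h^{(1)}$ is a Dirichlet GFF outside $\overline B$. The field $h^{(2)}$ is independent of it, equals $h$ in $B$, and is harmonic outside $\overline B$ and bounded at infinity.

Since $\nu$ is a function of $h^{(2)}$, under the rooted measure $h^{(1)}$ keeps its law and is independent of $(x,h^{(2)})$. Condition on this pair. As $\overline B\subset B(x,e^{-T})$, the field $h^{(2)}$ contributes nothing to $h'$. The claim is now the Markov property of $h^{(1)}$ in the exterior of the deterministic disc $B(x,e^{-T})$.
\end{proof}

\section{Reduction to local measures}\label{s:red}

In this section we assume Theorem~\ref{t:local} and prove the other results.

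\subsection{A multiplicative martingale}
A \emph{height family} is a family of random measures $\eta^D$ on $D\times\R$, finite on the sets $K\times[t,\infty)$, that obeys (GM) in the form \eqref{GM2} and obeys (AC) in the form $\eta^D(A\times\R)=0$. Put
\[
N^D(A,\varphi):=\eta^D\{(x,u)\colon x\in A,\ u+\varphi(x)\ge0\}.
\]
Every $\gamma$-family gives the height family $\eta^D=M^D\otimes\gamma e^{-\gamma u}du$, for which $N^D(A,\varphi)=\int_Ae^{\gamma\varphi}dM^D$. So both settings can be treated together.

Let $S_1,\dots,S_m$ be disjoint open squares with closures in $D$. Applying (GM) to $D\setminus\bigcup_i\partial S_i$ gives
\begin{equation}\label{squares}
\bigl(\eta^D|_{S_i\times\R}\bigr)_{i\le m}\laweq\bigl(\tau_{\Phi_{S_i}}\eta^{S_i}\bigr)_{i\le m},
\end{equation}
where $h^D,\eta^{S_1},\dots,\eta^{S_m}$ are independent.

\begin{lemma}\label{l:AC}
Shift invariance and {\rm(GM)} imply {\rm(AC)}.
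\end{lemma}

\begin{proof}
It suffices to treat a null set $A$ inside an open square $S$ with $\overline S\subset D$. Apply \eqref{squares} to $z+S$. By shift invariance, the probability that $\eta^D$ charges $(z+A)\times\R$ is the same for all small $z$. By Fubini's theorem it vanishes for almost every $z$.
\end{proof}

Let $\mathcal S_n$ be the set of open dyadic squares of side $2^{-n}$. For $\varphi$ continuous on $S$, define
\[
\ell_S(\varphi):=-\log Ee^{-N^S(S,\varphi)},\qquad
\Lambda_n(h):=\sum_{S\in\mathcal S_n}\ell_S(\Phi_S)\frac{\Leb|_S}{\Leb(S)} .
\]
Let $S_i$ be finitely many disjoint dyadic squares with closures in $D$, and let $s_i\in\R$. For large $n$, \eqref{squares} gives
\begin{equation}\label{LapN}
E\exp\Bigl\{-\sum_iN^D(S_i,s_i)\Bigr\}=E\exp\Bigl\{-\sum_i\Lambda_n(h^D+s_i)(S_i)\Bigr\}.
\end{equation}

\begin{proposition}\label{p:red}
For each height family there is an admissible kernel $\sigma$, carried by $(0,2]$, such that for every dyadic square $S_0$ and every $s\in\R$,
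\begin{equation}\label{conv}
\Lambda_n(h+s)(S_0)\longrightarrow\int_{S_0\times(0,2]}e^{\beta s}\,\MM_\sigma(dx,d\beta)\qquad\PP\text{-a.e.}
\end{equation}
If the family is shift invariant, then $\sigma_x$ does not depend on $x$.
\end{proposition}

\begin{proof}
Take $D\supset\overline{S_0}$ and put $L_n:=e^{-\Lambda_n(h^D)(S_0)}$. For $n$ beyond the generation of $S_0$, let $\mathcal F_n$ be generated by $h^D-\sum_{S\in\mathcal S_n,\,S\subseteq S_0}h^S$. These $\sigma$-fields increase. Together they generate $h^D$, because the subtracted sum tends to zero in $L^2$ against every test function.

For a square $S$ and its four children $S'$, (GM) reads
\[
e^{-\ell_S(\varphi)}=E\prod_{S'}e^{-\ell_{S'}(\varphi+\Phi^{S,S'})}.
\]
Given $\mathcal F_n$, the fields $h^S$ are independent. Hence $L_n$ is a bounded martingale, with a limit $L$. For $\theta\in(0,1)$, Jensen's inequality and \eqref{squares} give $EL_n^\theta\ge Ee^{-\theta N^D(S_0,0)}$. Letting $n\to\infty$ and then $\theta\downarrow0$ shows that $L>0$ a.s.

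By \eqref{equiv}, $\Lambda_n(h)(S_0)$ thus has a finite limit $\PP$-a.e., for every dyadic $S_0$. So $\Lambda_n$ converges vaguely to a Radon measure $\Lambda$. The function $\Phi_S|_S$ is determined by $h$ near $\overline S$ and increases with $h$, and $\ell_S$ is increasing. Therefore $\Lambda$ depends locally and monotonically on $h$.

For open $O$ with $\overline O\subset D$, exhausting $O$ by dyadic squares in \eqref{LapN} gives
\[
Ee^{-\Lambda(h^D)(O)}\ge Ee^{-N^D(O,0)}.
\]
Apply this to decreasing open sets that contain a given null set and whose areas tend to zero. By (AC), $\Lambda$ does not charge that null set.

Theorem~\ref{t:local} now gives $\Lambda=\Mbar_\sigma$. Since $\Lambda(\partial S_0)=0$ and $\PP$ is invariant under adding constants, \eqref{weyl} yields \eqref{conv} with $\beta$ ranging over $[0,2]$. As $s\to-\infty$ we have $N^D(S_0,s)\to0$, so \eqref{LapN} forces $\sigma_x(\{0\})=0$ for almost every $x$.

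Finally, suppose that the family is shift invariant. Then $\Lambda_n$ commutes with any given dyadic rational shift once $n$ is large, and so does $\Lambda$. By the uniqueness of $\sigma$, the map $x\mapsto\sigma_x$ has a dense set of periods. It is therefore a.e.\ constant.
\end{proof}

\subsection{Proofs of Theorem~\ref{t:main} and its corollaries}

\begin{proof}[Proof of Theorem~\ref{t:main}]
\emph{Existence.} Let $\sigma$ be admissible and carried by $(0,\gamma\wedge2]$. Given $h^D$, let $(x_i,w_i)$ be a Poisson process on $D\times(0,\infty)$ with intensity
\[
\int_{\beta<\gamma}\MM_\sigma^D(dx,d\beta)\,\frac{\beta/\gamma}{\Gamma(1-\beta/\gamma)}\,w^{-1-\beta/\gamma}dw,
\]
and set
\begin{equation}\label{construct}
M^D:=\MM_\sigma^D(\cdot\times\{\gamma\})+\sum_iw_i\delta_{x_i}.
\end{equation}
The exponential formula for Poisson processes gives \eqref{laplace}. Taking $f=\theta1_K$ and $\theta\downarrow0$ shows that $M^D$ is Radon. Conditions (AC) and (GM) follow from \eqref{laplace}, \eqref{weyl} and the decomposition $h^D=h^V+\Phi^{D,V}$.

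\emph{Representation.} Given a $\gamma$-family, let $\sigma$ be the kernel from Proposition~\ref{p:red}. For $s\ge0$, Jensen's inequality gives $\ell_S(\varphi+s)\le e^{\gamma s}\ell_S(\varphi)$. So the right side of \eqref{conv} is $O(e^{\gamma s})$ as $s\to\infty$, and $\sigma$ does not charge $\{\beta>\gamma\}$. By \eqref{LapN} and \eqref{conv}, formula \eqref{laplace} holds for $f=\sum_ie^{\gamma s_i}1_{S_i}$. These functions determine the law of a random Radon measure that does not charge the dyadic lines. Hence $M^D$ has the law of \eqref{construct}.

\emph{Uniqueness.} Suppose that \eqref{laplace} also holds with $\sigma'$. Use it in the squares of $\mathcal S_n$, together with \eqref{weyl}, to get
\begin{equation}\label{uniq}
L_n=E\bigl(e^{-\Mbar^D_{\sigma'}(S_0)}\bigm|\mathcal F_n\bigr)\longrightarrow e^{-\Mbar^D_{\sigma'}(S_0)}.
\end{equation}
Thus $\Mbar_{\sigma'}=\Mbar_\sigma$, and $\sigma'=\sigma$ by Theorem~\ref{t:local}.

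A constant kernel clearly gives a shift-invariant family. The remaining claims are contained in Lemma~\ref{l:AC} and Proposition~\ref{p:red}.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{c:diffuse} and~\ref{c:conj}]
The measures \eqref{construct} are a.s.\ non-atomic only if $\sigma$ does not charge $\{\beta<\gamma\}$. This proves Corollary~\ref{c:diffuse}.

From the definition, $\mu_\beta^{\lambda D}(\lambda\,dx)\laweq\lambda^{2+\beta^2/2}\mu_\beta^D(dx)$ jointly in $\beta$. So the family $\lambda^{-\kappa}M^{\lambda D}(\lambda\,dx)$ corresponds to the measure $\lambda^{2+\beta^2/2-\kappa\beta/\gamma}\sigma(d\beta)$. By uniqueness, \eqref{kappa} holds $\sigma$-a.e. Its left side is strictly decreasing on $(0,2]$, so $\sigma=c\delta_\beta$.

For conformal $f$ one has $\mu_\beta^{f(D)}\circ f\laweq|f'|^{2+\beta^2/2}\mu_\beta^D$; see \cite{DS} for $\beta<2$, and \cite[Theorem~13]{DRSV2} and \cite[Theorem~2.5]{BL} for $\beta=2$. The exponent equals $\kappa\beta/\gamma$, so \eqref{laplace} gives the rule for $M^D$.
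\end{proof}

\subsection{Proof of Theorem~\ref{t:points}}
Group the points of $\eta^D$ by their spatial coordinate. For each occupied position $x_i$, let $u_i$ be the largest height there, and let $\zeta_i\in\mathcal N$ list the heights relative to $u_i$. Put $\hat\eta^D:=\sum_i\delta_{(x_i,u_i,\zeta_i)}$.

This operation commutes with $\tau_\varphi$ and with sums over disjoint domains. By Lemma~\ref{l:AC}, for each Borel $F\subseteq\mathcal N$ the points $(x_i,u_i)$ with $\zeta_i\in F$ form a shift-invariant height family. Write $(1-e^{-1})\sigma_F$ for the finite measure that Proposition~\ref{p:red} assigns to it.

Fix $t\in\R$ and a dyadic square $S_0$ with $\overline{S_0}\subset D$. Below, $S$ ranges over the squares of $\mathcal S_n$ inside $S_0$. Given $h^D$, consider the points of $\tau_{\Phi_S}\hat\eta^S$ of height at least $t$. Let $d_S$ be the conditional probability that there are two or more of them. Let $p_S(\cdot)$ be the conditional probability that there is exactly one and that its coordinates $(u,\zeta)$ lie in the given set.

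The process $\hat\eta^D$ has finitely many such points over $S_0$, at distinct positions. By \eqref{squares}, $E\prod_S(1-d_S)\to1$, and so $\sum_Sd_S\to0$ in probability.

For a function $f(u,\zeta)\ge0$ that vanishes for $u<t$, put
\[
q_S(f):=1-E\bigl(e^{-\langle\tau_{\Phi_S}\hat\eta^S,f\rangle}\bigm|h^D\bigr)=\int(1-e^{-f})\,dp_S+O(d_S).
\]
We have $q_S(f)\le Cq_S(1_{\{u\ge t\}})$. Apply \eqref{conv} with $F=\mathcal N$ and $s=-t$. The limit measure has no atoms in $x$, so $\max_Sq_S(f)\to0$, while $\sum_Sq_S(f)$ stays bounded. Hence
\begin{equation}\label{poisson}
\prod_S\bigl(1-q_S(f)\bigr)=\exp\Bigl\{-\sum_S\int(1-e^{-f})\,dp_S+o(1)\Bigr\},
\end{equation}
where $o(1)\to0$ in probability. Take $f=1_{[t',\infty)\times F}$ with $t'\ge t$ and compare with \eqref{conv}. This gives
\begin{equation}\label{pS}
\sum_Sp_S\bigl([t',\infty)\times F\bigr)\longrightarrow\int e^{-\beta t'}\mu_\beta^D(S_0)\,\sigma_F(d\beta)\quad\text{in probability.}
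\end{equation}

The left side is additive in $F$, so $\sigma_F$ is additive by the uniqueness in Theorem~\ref{t:local}. If $F_k\downarrow\emptyset$, then \eqref{LapN} and \eqref{conv} show that $\sigma_{F_k}\downarrow0$. A positive bimeasure on standard Borel spaces extends to a measure on the product. Thus $\sigma_F=\sigma(\cdot\times F)$ for a finite measure $\sigma$.

Now let $f$ be a step function built from sets $[t',t'')\times F$. By \eqref{pS}, the product \eqref{poisson} converges in probability to the Laplace functional of the Poisson process with intensity \eqref{intensity} over $S_0$. Multiply over finitely many disjoint squares $S_0$ and take expectations. This identifies the law of $\hat\eta^D$.

Conversely, \eqref{intensity} defines a family obeying (GM), by \eqref{weyl}. Its positions $x_i$ are distinct, and the argument in \eqref{uniq} recovers $\sigma(\cdot\times F)$ from it. This proves existence and uniqueness.

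Under (1), uniqueness gives $\lambda^{2+\beta^2/2}=\lambda^{2\beta}$ for $\sigma$-a.e.\ $\beta$, that is, $\beta=2$. If $\sigma$ charges $\{\beta\le\beta_0\}$ for some $\beta_0<2$, then the probability in (2) is at least $ce^{-\beta_0t}$ for $t\ge0$. So (2) also forces $\beta=2$. \qed

\section{A first moment below the barrier}\label{s:mom}

\subsection{The main estimate}
For $b\in\N$, put $a_t:=2t+b-X_t$ and define the events
\[
G_b:=\{X_0>-b,\ a_t>0\text{ for all }t\ge0\},\qquad G_{b,T}:=\{X_0>-b,\ a_t>0\text{ for }t\in[0,T]\}.
\]
These are sets of pairs $(x,h)$. By Lemma~\ref{l:unif}(a),
\begin{equation}\label{exhaust}
\text{for a.e.\ }h\text{ and each compact }K,\text{ there is }b\text{ with }(x,h)\in G_b\text{ for all }x\in K.
\end{equation}
A local measure with rooted measure $\QQ$ is called \emph{tame} if $K\mapsto\QQ(x\in K,\,G_b)$ is $\sigma$-finite for every $b$.

For the rest of this section, $\Lambda$ is a monotone local measure. We do not yet know that it has no atoms, so we truncate them:
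\[
\Lambda^\flat(dx):=w(x)\Lambda(dx),\qquad w(x):=1\wedge\Lambda(\{x\})^{-1}.
\]
This is again a monotone local measure.

\begin{proposition}\label{p:tame}
The measure $\Lambda^\flat$ is tame.
\end{proposition}

The proof uses two lemmas. The first says that a small disc carries little mass if the field on it is somewhat below its maximal level.

For $k\ge1$, let $\BB_k$ be the family of open discs of radius $r_k:=e^{-k}/100$ centered on $r_k\Z^2$. Let $\BB_k(x)$ consist of those that meet the annulus $\{e^{-k-1}\le|y-x|\le e^{-k}\}$. They cover this annulus, and their number is bounded. For $B\in\BB_k(x)$, the concentric disc $2B$ of twice the radius satisfies
\begin{equation}\label{2B}
\overline{2B}\subset\{e^{-k-2}<|y-x|<e^{-k+1}\}.
\end{equation}
For $\varphi$ harmonic in $2B$, let
\[
v_B(\varphi):=E\bigl[1\wedge\Lambda(h^{2B}+\varphi)(B)\bigr].
\]
This is well defined by \eqref{equiv}, and $v_B(\Phi_{2B})$ is the conditional mean of $1\wedge\Lambda(B)$ given $h-h^{2B}$. If $\varphi\le\varphi'$ on $B$, then $v_B(\varphi)\le v_B(\varphi')$. Indeed, $(\varphi'-\varphi)|_B$ extends to a non-negative Lipschitz function of compact support. For $B\in\BB_k$ set
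\[
s_k:=2k-k^{1/8},\qquad v(B):=v_B(s_k),\qquad U_m(x):=\sum_{k\ge m}\ \sum_{B\in\BB_k(x)}v(B).
\]

\begin{lemma}\label{l:small}
The function $U_1$ is locally integrable.
\end{lemma}

The second lemma bounds the first moment of the points that are far from the barrier at one large integer time $T$. Tile $\C$ by half-open squares of side $e^{-T}/4$, and let $S_T(x)$ be the tile containing $x$. Put
\[
w_T(x):=1\wedge\Lambda(S_T(x))^{-1},\qquad H_T:=\bigl\{3A\sqrt T\le a_T\le5T,\ R_T(x)\le A\sqrt T\bigr\}.
\]
We write $|\cdot|$ for the total mass of a measure.

\begin{lemma}\label{l:depth}
For each $b$ there is $k_0$ with the following property. Let $m\ge k_0$, and let $K$ be a Borel set of diameter at most $e^{-m}$ on which $U_m\le1/12$. Then the measures
\[
\QQ_T:=1_K(x)\,1_{G_{b,T}\cap H_T}\,w_T(x)\Lambda(dx)\PP(dh)
\]
satisfy $\limsup_{T\to\infty}|\QQ_T|<\infty$.
\end{lemma}

We first show how monotonicity removes the restriction to $H_T$.

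\begin{proof}[Proof of Proposition~\ref{p:tame}]
Fix $b$. By Lemma~\ref{l:small}, $U_m\to0$ almost everywhere. So countably many sets $K$ as in Lemma~\ref{l:depth} cover the plane up to a null set. It suffices to prove that the rooted measure of $\Lambda^\flat$ is finite on $\{x\in K\}\cap G_b$ for each of them.

The event
\[
\Omega:=\{|h_0(x)|\le b\text{ for some }x\in\overline K\}
\]
has finite $\PP$-measure, because the oscillation of $h_0^\circ$ on $\overline K$ is integrable. For $\epsilon>0$, the measure
\[
\QQ^\epsilon:=e^{-\epsilon\Lambda(K)}\,1_K(x)1_{G_b}\,\Lambda^\flat(dx)\PP(dh)
\]
is therefore finite, with mass at most $\PP(\Omega)/\epsilon$. We claim that, for a universal $p>0$,
\begin{equation}\label{claim}
\liminf_{T\to\infty}\QQ^\epsilon(H_T)\ge p\,|\QQ^\epsilon|.
\end{equation}

Tile $\C$ by half-open squares $S$ of side $e^{-2T}$. For a tile with center $z$, put
\[
\chi_S:=h_T(z)-\tfrac12\bigl(h_{T/2}(z)+h_{3T/2}(z)\bigr),\qquad
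\varphi_S(y):=\Bigl(1-\tfrac2T\bigl|T+\log|y-z|\bigr|\Bigr)_+ .
\]
By L\'evy's construction of Brownian motion, $\chi_S$ is centered Gaussian with variance $T/4$ and is independent of $h-\chi_S\varphi_S$. For large $T$, the function $\varphi_S$ vanishes near $\overline S$ and on all unit circles centered in $S$.

Adding a positive multiple of $\varphi_S$ to $h$ thus leaves $\Lambda^\flat|_S$ unchanged, and also $h_0(x)$ for $x\in S$. It can only increase $\Lambda(K)$ and the other circle averages. So, given $h-\chi_S\varphi_S$, the weight
\[
e^{-\epsilon\Lambda(K)}\int_{S\cap K}1_{G_b}\,\Lambda^\flat(dx)
\]
is non-increasing in $\chi_S$. More precisely, by Fubini's theorem the required inequality holds for almost every pair of values of $\chi_S$. This is enough for Chebyshev's correlation inequality, which gives
\begin{equation}\label{harris}
\QQ^\epsilon\bigl(x\in S,\ \chi_S\le-4A\sqrt T\bigr)\ge p\,\QQ^\epsilon(x\in S).
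\end{equation}
Here $p$ is the probability that a standard normal variable is at most $-8A$.

Since $\QQ^\epsilon$ is finite, outside a set of vanishing $\QQ^\epsilon$-measure the bounds of Lemma~\ref{l:unif}(b) hold at time $T$, and $|h_t|\le2t$ near $K$ for all $t\ge T/2$. Together with the event in \eqref{harris}, these bounds give
\[
-2T\le X_T\le h_T(z)+A\sqrt T\le2T-3A\sqrt T,
\]
and hence $H_T$ for large $T$. Summing \eqref{harris} over the tiles proves \eqref{claim}.

Finally, $w_T\to w>0$ pointwise. Therefore
\[
\QQ^\epsilon(H_T)\le\QQ^\epsilon(w_T<w/2)+2|\QQ_T|=o(1)+2|\QQ_T|.
\]
By \eqref{claim} and Lemma~\ref{l:depth}, $|\QQ^\epsilon|$ is bounded uniformly in $\epsilon$. Let $\epsilon\downarrow0$.
\end{proof}

\subsection{Proof of Lemma~\ref{l:small}}
It suffices to show that, for each compact $K$ and all large $k$,
\begin{equation}\label{goal}
e^{-2k}\sum_{B\in\BB_k,\ B\cap K\ne\emptyset}v(B)\le Ck^{-2},
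\end{equation}
because $\{x\colon B\in\BB_k(x)\}$ has area $O(e^{-2k})$. The idea is that the field exceeds $s_k$ on many discs while the total mass stays finite.

Split the discs in \eqref{goal} into a bounded number of classes with two properties. Within a class, the discs $2B$ are disjoint. Moreover, there are $O(k^6)$ disjoint discs $\Delta$ of radius $k^{-3}$ such that the center of every $B$ in the class lies in some $\frac12\Delta$. From now on we sum over one class only.

\smallskip\noindent\emph{Step 1: a second moment bound in one $\Delta$.}
Rescale $\Delta$ to the unit disc. Each $2B$ in it then has radius $e^{-n}$, where $n=k-3\log k+\log50$, and a center $z$ with $|z|\le1/2$. In this step, $h_t$ denotes the circle averages of the rescaled Dirichlet field $h^\Delta$. Note that $h_n(z)=\Phi^{\Delta,2B}(z)$. Let $E_B$ be the event that
\[
h_t(z)\le2t\text{ on }[1,n],\qquad h_n(z)\ge2n-1,\qquad\sup_B\bigl|\Phi^{\Delta,2B}-h_n(z)\bigr|\le\log k.
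\]
By the ballot estimate, the first two conditions have probability at least $ck^{-3/2}e^{-2n}$.

For $y\in B$, the covariance of $\Phi^{\Delta,2B}(y)$ and $h_n(z)$ is $n+\log|1-y\bar z|$. Tilting by $e^{2h_n(z)}$ therefore shifts $\Phi^{\Delta,2B}-h_n(z)$ by a bounded function. By (G), the probability that the second condition holds and the third fails is at most $Ce^{-2n-c(\log k)^2}$. Hence, for large $k$,
\[
ck^{-3/2}e^{-2n}\le P(E_B)\le P\bigl(h_n(z)\ge2n-1\bigr)\le Ce^{-2n}.
\]

Let $B'\ne B$ have center $z'$, and put $s:=\max\{1,\log(2/|z-z'|)\}\le n$. The discs of radius $e^{-s}$ about $z$ and $z'$ are disjoint, so $h_n(z')-h_s(z')$ is independent of $h_n(z)$. On $E_{B'}$ this increment is at least $2(n-s)-1$. Thus
\[
P(E_B\cap E_{B'})\le Ce^{-2n}e^{-2(n-s)}\le Ce^{-4n}|z-z'|^{-2}.
\]

Put $Z_\Delta:=\sum_{B\subset\Delta}v(B)1_{E_B}$ and $V_\Delta:=e^{-2n}\sum_{B\subset\Delta}v(B)$. Since $v\le1$ and $\sum_{z'}e^{-2n}|z-z'|^{-2}\le Ck$, we obtain
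\[
EZ_\Delta\ge ck^{-3/2}V_\Delta,\qquad EZ_\Delta^2\le CkV_\Delta .
\]
For $\theta\in(0,1]$ and $Z\ge0$ we have $1\wedge Z\ge\theta Z-\theta^2Z^2$. Taking $\theta$ to be a small multiple of $k^{-5/2}$ gives
\begin{equation}\label{Zlow}
E(1\wedge Z_\Delta)\ge ck^{-4}V_\Delta .
\end{equation}

\smallskip\noindent\emph{Step 2: summing over $\Delta$.}
If independent $[0,1]$-valued variables have total mean $u$, then by Chebyshev's inequality their sum is below $u/2$ with probability at most $4/u$. So tightness of such sums implies boundedness of their means. The conditional version gives tightness of the conditional means.

Work with $h^D$ for a large disc $D$. The sums $\sum_B1\wedge\Lambda(B)$ are bounded by the mass of a fixed compact set, so they are tight in $k$. Their terms are independent given the field outside the discs $2B$. Hence $\sum_Bv_B(\Phi_{2B})$ is tight.

The value of $\Phi_\Delta$ at the center of $\Delta$ has variance $O(\log k)$, and its oscillation on $\frac34\Delta$ is controlled by (G). With probability tending to one, therefore, $\Phi_\Delta\ge-(\log k)^2$ on $\frac34\Delta$ for every $\Delta$. On this event, $E_B$ implies that on $B$
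\[
\Phi_{2B}=\Phi_\Delta+\Phi^{\Delta,2B}\ge2k-O\bigl((\log k)^2\bigr)\ge s_k,
\]
and so $v_B(\Phi_{2B})\ge v(B)$. It follows that $\sum_\Delta Z_\Delta$ is tight.

The $Z_\Delta$ are independent, so $\sum_\Delta E(1\wedge Z_\Delta)$ is bounded in $k$. By \eqref{Zlow}, $\sum_\Delta V_\Delta\le Ck^4$. Since $e^{-2n}$ is a constant multiple of $k^6e^{-2k}$, this is \eqref{goal}. \qed

\subsection{Proof of Lemma~\ref{l:depth}}
The measure $w_T\Lambda$ gives mass at most one to each tile, and $\QQ_T$ is carried by the event $\Omega$ defined above. So $\QQ_T$ is finite. Assume that it is non-zero, and let $P_T$ be its normalization. We will show that, for large $T$,
\begin{equation}\label{half}
P_T(Y<1)\ge\tfrac12,\qquad\text{where }Y:=\Lambda\bigl(K\setminus B(x,e^{2-T})\bigr).
\end{equation}
This proves the lemma. Indeed, $B(x,e^{2-T})$ meets at most $C_0$ tiles, where $C_0$ is universal. If $Y<1$ for some $x$, then $\int_Kw_T\,d\Lambda\le1+C_0$. Hence \eqref{half} gives $|\QQ_T|\le2(1+C_0)\PP(\Omega)$.

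\smallskip\noindent\emph{Step 1: the radial part.}
Lemma~\ref{l:markov} applies to the restriction of $1_Kw_T\Lambda$ to each tile. Under $P_T$, condition on $x$, on $a_0$ and on the modes on $[T,\infty)$. Then $a$ is, on $[0,T]$, a Brownian bridge conditioned to stay positive, and it is independent of the lateral part of $h'$.

Write $a=|\omega|$, where $\omega$ is a three-dimensional Brownian bridge whose endpoint has a random direction. We condition on that direction too. Since $a_0<2b$ and $a_T\le5T$, the drift of $\omega$ is at most $6$ for large $T$.

The vector $\omega_k$ has covariance $k(1-k/T)$ times the identity. For $k\le T/2$ its density is therefore at most $Ck^{-3/2}$. For $k>T/2$ its mean has norm at least $a_T/2-2b$, which exceeds $\sqrt T+4k^{1/8}$ for large $T$. Its density on the ball of radius $4k^{1/8}$ is then at most $\sup_{r>0}r^{-3}e^{-T/(2r^2)}\le CT^{-3/2}$. In both cases, $|\omega_k|\le4k^{1/8}$ has probability at most $Ck^{-9/8}$.

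Let $I_k:=[k-1,k+2]$. The oscillation of $\omega$ on $I_k$ has uniformly Gaussian tails, and so
\begin{equation}\label{rad1}
P_T\Bigl(\min_{I_k}a<3k^{1/8}\Bigr)\le Ck^{-9/8},\qquad1\le k\le T-3.
\end{equation}
Similarly, since $a_T\ge3A\sqrt T$,
\begin{equation}\label{rad2}
P_T\Bigl(\min_{[T-\log T-1,\,T]}a<2A\sqrt T\Bigr)\longrightarrow0 .
\end{equation}

\smallskip\noindent\emph{Step 2: the lateral part.}
For $B\in\BB_k(x)$ with $k\le T-3$, let $\Xi_B$ be the harmonic extension into $2B$ of the lateral part of $h'$. This lateral part has zero average on circles about $x$. So $\Xi_B(y)$ is its integral against a measure of mass zero, namely harmonic measure on $\partial(2B)$ minus the uniform measure on $\partial B(x,e^{-k})$. After rescaling, the positions of $B$ relative to $x$ range over a compact set. By (G),
\begin{equation}\label{lat}
P_T\Bigl(\max_{B\in\BB_k(x)}\sup_B\Xi_B>k^{1/8}\Bigr)\le Ce^{-ck^{1/4}}.
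\end{equation}
Use \eqref{outside} and \eqref{2B}, and apply the maximum principle to the extension of the radial part. On $H_T$ this gives
\begin{equation}\label{Phi}
\sup_B\Phi_{2B}\le2k+4+b-\min_{I_k}a+\sup_B\Xi_B+A\sqrt T\,e^{-(T-3-k)} .
\end{equation}

Let $\mathcal G$ be the event that the event in \eqref{rad2} fails and that the events in \eqref{rad1} and \eqref{lat} fail for all $m\le k\le T-3$. Choose $k_0$ so large that $k_0^{1/8}\ge5+b$ and $P_T(\mathcal G)\ge3/4$ for large $T$.

If $k\le T-\log T$, the last term of \eqref{Phi} is at most $1$ for large $T$. If $k>T-\log T$, it is at most $A\sqrt T$, while $\min_{I_k}a\ge2A\sqrt T$ on $\mathcal G$. In both cases, on $\mathcal G$,
\begin{equation}\label{good}
\sup_B\Phi_{2B}\le s_k\quad\text{and}\quad a_{k-1}\wedge a_{k+2}\ge1
\end{equation}
for all $m\le k\le T-3$ and $B\in\BB_k(x)$.

\smallskip\noindent\emph{Step 3: the mass away from the root.}
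Fix such a $k$ and a disc $B\in\BB_k$. Define $\QQ_T^k$ like $\QQ_T$, but without the requirement $a_t>0$ for $t\in(k-1,k+2)$. On $\{B\in\BB_k(x)\}$, \eqref{2B} and locality show that neither the remaining constraints nor $w_T\Lambda|_{S_T(x)}$ depend on $h^{2B}$. Neither do the conditions \eqref{good}. Integrating out $h^{2B}$ gives
\[
\int_{\mathcal G\cap\{B\in\BB_k(x)\}}\bigl(1\wedge\Lambda(B)\bigr)\,d\QQ_T
\le v(B)\,\QQ_T^k\bigl(B\in\BB_k(x),\ a_{k-1}\wedge a_{k+2}\ge1\bigr).
\]
A Brownian bridge of duration $3$ between points of $[1,\infty)$ stays positive with probability at least $1-e^{-2/3}>1/3$. By Lemma~\ref{l:markov}, the right side is therefore at most $3v(B)\,\QQ_T(B\in\BB_k(x))$.

The discs of $\BB_k(x)$, $m\le k\le T-3$, cover $K\setminus B(x,e^{2-T})$. If $Y\ge1$, then the sum of $1\wedge\Lambda(B)$ over these discs is at least one. Summing over $k$ and $B$ yields
\[
P_T\bigl(\mathcal G\cap\{Y\ge1\}\bigr)\le3\sup_KU_m\le\tfrac14 .
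\]
Together with $P_T(\mathcal G)\ge3/4$, this proves \eqref{half}. \qed

\section{Identification with multiplicative chaos}\label{s:id}

\subsection{The rooted measure of a tame local measure}

\begin{proposition}\label{p:martin}
There are probability laws $\Pi_{b,\beta}$ for the modes, indexed by $b\in\N$ and $\beta\in[-2,2]$, with the following property. If $\QQ$ is the rooted measure of a tame local measure, then
\[
\beta:=\lim_{T\to\infty,\ T\in\N}X_T/T
\]
exists $\QQ$-a.e., and under $\QQ|_{G_b}$ the conditional law of the modes given $(x,\beta)$ is $\Pi_{b,\beta}$. Moreover, $\Pi_{b,\beta}(G_1)>0$, and $\Pi_{b,\beta}=\WW_\beta(\,\cdot\mid G_b)$ when $\beta<2$.
\end{proposition}

\begin{proof}
By tameness and \eqref{exhaust}, we may restrict $\QQ$ to a set $\{x\in K\}\cap G_b$ of finite measure. Let $\mathcal T_T$ be generated by $x$ and the modes on $[T,\infty)$. Lemma~\ref{l:markov}, applied to small pieces of $K$, gives the conditional law of the remaining modes. We compute its limit along any subsequence on which $a_T/T$ converges to some $v$. By Lemma~\ref{l:unif}(a), the sequence $a_T/T$ is bounded and $v\in[0,4]$.

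Given $\mathcal T_T$, the lateral modes are independent of the radial part. They are Ornstein--Uhlenbeck processes run backwards from their values at time $T$. By Lemma~\ref{l:unif}(b), each of these values is $O(\sqrt T)$. So the lateral modes converge in law to the stationary ones. On negative times, $X-X_0$ is an independent Brownian motion for every $T$.

The transition density of Brownian motion killed at zero is
\[
p_t(a,a')=\sqrt{2/(\pi t)}\;e^{-(a^2+a'^2)/(2t)}\sinh(aa'/t).
\]
Since $X_T-X_0=2T-(a_T-a_0)$, the conditional density of $a_0$ on $(0,2b)$ is proportional to $e^{-2a_0}p_T(a_0,a_T)$. Fix $t>0$, and take as reference measure Brownian motion started from Lebesgue measure on $(0,2b)$ and restricted to paths that stay positive on $[0,t]$. The conditional density of $a|_{[0,t]}$ is then proportional to $e^{-2a_0}p_{T-t}(a_t,a_T)$. By dominated convergence, it tends to the density proportional to
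\[
e^{-2a_0}\,\frac{\sinh(va_t)}v,
\]
where the fraction means $a_t$ if $v=0$. This defines a limit law $\Pi_{b,2-v}$.

Different values of $v$ give different laws of $a_0$. By the reverse martingale theorem, the conditional laws converge a.e.\ along the full sequence. Hence $a_T/T$ has only one limit point. So $\beta=2-v$ exists, and the conditional law given $\bigcap_T\mathcal T_T$ is $\Pi_{b,\beta}$. The pair $(x,\beta)$ is measurable for this $\sigma$-field, which proves the first claim.

For $v>0$, Girsanov's theorem shows that under $\WW_\beta|_{G_b}$ the density of $a|_{[0,t]}$ is proportional to
\[
e^{-\beta a_0}e^{v(a_t-a_0)}(1-e^{-2va_t})=2e^{-2a_0}\sinh(va_t).
\]
Thus $\Pi_{b,\beta}=\WW_\beta(\,\cdot\mid G_b)$. For $v=0$, the process $a$ is a three-dimensional Bessel process with a positive initial density on $(0,2b)$. In both cases $G_1$ has positive probability.
\end{proof}

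For a tame local measure, define
\[
\pi_b(dx,d\beta):=\QQ(x\in dx,\ \beta\in d\beta,\ G_b),\qquad\pi:=\pi_1 .
\]

\begin{corollary}\label{c:det}
A tame local measure $\Lambda$ is determined by $\pi$. If it is monotone, then $\pi(\beta<0)=0$. If $\Lambda(h+s)=e^{2s}\Lambda(h)$ for all constants $s$, then $\pi(\beta<2)=0$.
\end{corollary}

\begin{proof}
Since $G_1\subseteq G_b$, Proposition~\ref{p:martin} gives $\pi=\Pi_{b,\beta}(G_1)\,\pi_b$. So $\pi$ determines every $\pi_b$, and hence the joint law of the root and the modes on every $G_b$. The root and the modes determine $h$. By \eqref{exhaust}, $\pi$ thus determines $\Lambda(h)(dx)\PP(dh)$, and therefore $\Lambda$.

On $\{\beta<2\}$ the same argument gives $\QQ=\pi(dx,d\beta)\,\WW_\beta/\WW_\beta(G_1)$. Let $J\subseteq\C\times[-2,2-\delta]$ satisfy $\pi(J)<\infty$. Then
\[
F(s):=\QQ\bigl((x,\beta)\in J,\ X_0\in[s,s+1]\bigr)=\int_Jc(\beta)e^{\beta s}\,\pi(dx,d\beta),
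\]
where $c$ is positive and bounded on $[-2,2-\delta]$.

Adding a constant to $h$ preserves $\PP$ and $\beta$. If $\Lambda$ is monotone, then locality gives $\Lambda(h+s)\ge\Lambda(h)$ for $s\ge0$, so $F$ is non-decreasing. This forces $\pi(J)=0$ whenever $J\subseteq\{\beta<0\}$. Under the last hypothesis $F(s)=e^{2s}F(0)$, which forces $\pi(J)=0$ for every $J$ as above.
\end{proof}

\subsection{Proof of Theorem~\ref{t:local}}
We first compute $\pi_b$ for the chaos measures. The measure $\mu_2$ is local, monotone and non-atomic, so it is tame by Proposition~\ref{p:tame}. By Corollary~\ref{c:det} and translation invariance, its measure $\pi_b$ equals $m_b(2)\Leb\otimes\,\delta_2$ for a constant $m_b(2)$. This constant is finite by tameness, and positive because $\mu_2\ne0$.

For $\beta\in[0,2)$, put
\[
m_b(\beta):=\frac{\WW_\beta(G_b)}{2-\beta}=\int_{-b}^be^{\beta s}\,\frac{1-e^{-2(2-\beta)(b-s)}}{2-\beta}\,ds .
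\]
For each $b$, the function $m_b$ is bounded above and away from zero on $[0,2]$. By \eqref{girsanov} and the previous paragraph, for any kernel $\sigma$ the rooted measure of $\Mbar_\sigma$ has
\begin{equation}\label{pib}
\pi_b(dx,d\beta)=m_b(\beta)\,\sigma_x(d\beta)\,dx .
\end{equation}

Suppose that the total mass of $\sigma$ is locally integrable. By \eqref{pib}, $\int_K1_{G_b}\,d\Mbar_\sigma$ is a.e.\ finite for every compact $K$ and every $b$. By \eqref{exhaust} and \eqref{equiv}, $\sigma$ is admissible.

For every admissible $\sigma$, Section~\ref{s:chaos} shows that $\Mbar_\sigma$ is a monotone local measure. By \eqref{pib}, it determines $\sigma$.

It remains to prove surjectivity. Let $\Lambda$ be a monotone local measure. By Proposition~\ref{p:tame}, $\Lambda^\flat$ is tame. By Corollary~\ref{c:det}, its measure $\pi$ is carried by $\C\times[0,2]$. The first marginal of $\pi$ is $\sigma$-finite and absolutely continuous. So there is a kernel $\sigma$ with
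\[
\pi(dx,d\beta)=m_1(\beta)\,\sigma_x(d\beta)\,dx .
\]
Partition $\C$ into countably many bounded Borel sets $K_i$ on each of which $\sigma_x([0,2])$ is bounded. Then $1_{K_i}\Lambda^\flat$ and $1_{K_i}\Mbar_\sigma$ are tame local measures with the same $\pi$. They coincide by Corollary~\ref{c:det}.

Thus $\Lambda^\flat=\Mbar_\sigma$, and in particular $\sigma$ is admissible. Since $\Mbar_\sigma$ has no atoms, neither does $\Lambda$. Hence $\Lambda=\Lambda^\flat=\Mbar_\sigma$. \qed

\begin{thebibliography}{99}

\bibitem{ARV} R.~Allez, R.~Rhodes and V.~Vargas (2013). Lognormal $\star$-scale invariant random measures. \emph{Probab. Theory Related Fields} \textbf{155}. arXiv:1102.1895.

\bibitem{ABM} G.~Alsmeyer, J.D.~Biggins and M.~Meiners (2012). The functional equation of the smoothing transform. \emph{Ann. Probab.} \textbf{40}.

\bibitem{BJRV} J.~Barral, X.~Jin, R.~Rhodes and V.~Vargas (2013). Gaussian multiplicative chaos and KPZ duality. \emph{Commun. Math. Phys.} \textbf{323}.

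\bibitem{BP} N.~Berestycki and E.~Powell. \emph{Gaussian Free Field and Liouville Quantum Gravity}. Cambridge Studies in Advanced Mathematics \textbf{220}. arXiv:2404.16642.

\bibitem{BK} J.D.~Biggins and A.E.~Kyprianou (2005). Fixed points of the smoothing transform: the boundary case. \emph{Electron. J. Probab.} \textbf{10}.

\bibitem{BGL} M.~Biskup, S.~Gufler and O.~Louidor (2024). Near-maxima of the two-dimensional discrete Gaussian free field. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} \textbf{60}.

\bibitem{BL16} M.~Biskup and O.~Louidor (2016). Extreme local extrema of two-dimensional discrete Gaussian free field. \emph{Commun. Math. Phys.} \textbf{345}, 271--304.

\bibitem{BL18} M.~Biskup and O.~Louidor (2018). Full extremal process, cluster law and freezing for the two-dimensional discrete Gaussian free field. \emph{Adv. Math.} \textbf{330}, 589--687.

\bibitem{BL19} M.~Biskup and O.~Louidor (2019). On intermediate level sets of two-dimensional discrete Gaussian free field. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} \textbf{55}, 1948--1987.

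\bibitem{BL} M.~Biskup and O.~Louidor (2020). Conformal symmetries in the extremal process of two-dimensional discrete Gaussian Free Field. \emph{Commun. Math. Phys.} \textbf{375}. arXiv:1410.4676.

\bibitem{CCSZ} X.~Chen, A.~Chowdhury, A.~Shekhar and S.~Zhu (2026). Locally finite fixed points of branching Brownian motion. arXiv:2608.23202.

\bibitem{CGS} X.~Chen, C.~Garban and A.~Shekhar (2020). The fixed points of branching Brownian motion. arXiv:2012.03917.

\bibitem{DRSV1} B.~Duplantier, R.~Rhodes, S.~Sheffield and V.~Vargas (2014). Critical Gaussian multiplicative chaos: convergence of the derivative martingale. \emph{Ann. Probab.} \textbf{42}, 1769--1808.

\bibitem{DRSV2} B.~Duplantier, R.~Rhodes, S.~Sheffield and V.~Vargas (2014). Renormalization of critical Gaussian multiplicative chaos and KPZ relation. \emph{Commun. Math. Phys.} \textbf{330}, 283--330.

\bibitem{DS} B.~Duplantier and S.~Sheffield (2011). Liouville quantum gravity and KPZ. \emph{Invent. Math.} \textbf{185}.

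\bibitem{DL} R.~Durrett and T.M.~Liggett (1983). Fixed points of the smoothing transformation. \emph{Z. Wahrsch. Verw. Gebiete} \textbf{64}, 275--301.

\bibitem{GWZ} H.~Guo, K.~Wang and M.~Zhou (2026). The Hamel--Nadirashvili conjecture for the Fisher--KPP equation. arXiv:2610.27896.

\bibitem{HRV} Y.~Huang, R.~Rhodes and V.~Vargas (2018). Liouville quantum gravity on the unit disk. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} \textbf{54}, 1694--1730.

\bibitem{JS} J.~Junnila and E.~Saksman (2017). Uniqueness of critical Gaussian chaos. \emph{Electron. J. Probab.} \textbf{22}.

\bibitem{Kahane} J.-P.~Kahane (1985). Sur le chaos multiplicatif. \emph{Ann. Sci. Math. Qu\'ebec} \textbf{9}, 105--150.

\bibitem{MM} P.~Maillard and B.~Mallein (2021). On the branching convolution equation $\mathcal E=\mathcal Z\circledast\mathcal E$. arXiv:2106.02544.

\bibitem{Powell} E.~Powell (2018). Critical Gaussian chaos: convergence and uniqueness in the derivative normalisation. \emph{Electron. J. Probab.} \textbf{23}. arXiv:1704.06058.

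\bibitem{RSV} R.~Rhodes, J.~Sohier and V.~Vargas (2014). L\'evy multiplicative chaos and star scale invariant random measures. \emph{Ann. Probab.} \textbf{42}. arXiv:1201.5219.

\bibitem{Shamov} A.~Shamov (2016). On Gaussian multiplicative chaos. \emph{J. Funct. Anal.} \textbf{270}, 3224--3261.

\bibitem{Wong} M.D.~Wong (2019). Tail universality of critical Gaussian multiplicative chaos. arXiv:1912.02755.

\end{thebibliography}
\end{document}
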